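\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\evp}[1]{\bar\omega^{#1}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Homogenization in random environments\\ with one balanced direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random walks with bounded steps in an i.i.d.\ random environment on
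$\Z^d$, assuming only that the walk is a nondegenerate martingale in a single
direction. The disorder in the other $d-1$ directions is arbitrary. We prove an
ergodic theorem for the environment viewed from the particle and characterize
the limiting invariant measure. It follows that the balanced coordinates satisfy
a quenched invariance principle and that the corresponding Dirichlet problem
homogenizes at a logarithmic rate. The results hold in every dimension, with no
smallness, symmetry or ballisticity assumption, and independence is needed only
along the balanced direction.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns random walks in a random environment (RWRE) on $\Z^d$ that
are balanced in one direction only, and the homogenization of their generators.

If the environment is balanced in all directions, the generator is a purely
second-order operator in non-divergence form. The Aleksandrov--Bakelman--Pucci
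(ABP) maximum principle then produces an invariant measure for the environment
viewed from the particle. The invariance principle \cite{PV,L,GZ,BD} and the
convergence rates \cite{GT,GST} are built on this measure. A random drift in
even one direction destroys this mechanism. For non-reversible walks that are
not ballistic, the known limit theorems require, for instance, weak disorder
\cite{BK,Baur}, a Dirichlet law \cite{Sabot}, or five coordinates that perform
a simple random walk \cite{BSZ}. We show that one balanced direction is enough
for the ergodic theorem, whatever the disorder in the remaining directions.

\subsection{Settings}

Fix $d\ge1$, a finite set of steps $U\subset\Z^d$, and an integer $M\ge1$ with
$|e|\le M$ for all $e\in U$. An \emph{environment} $\omega$ assigns to each
$x\in\Z^d$ a probability vector $\omega(x,\cdot)$ on $U$. We write $\Omega$ for
the set of environments, $\theta_x\omega:=\omega(x+\cdot,\cdot)$ for the shifts,
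and $\PP$ for the law of the environment, with expectation $\E$.

The random walk $(X_t)_{t\ge0}$ in $\omega$ is the discrete-time Markov chain
with generator
\[
L_\omega u(x):=\sum_{e\in U}\omega(x,e)\,[u(x+e)-u(x)].
\]
Its law when started at $x$ is $P^x_\omega$, with expectation $E^x_\omega$. The
superscript is omitted when $x=0$. The local drift and second moment are
\[
b(\omega):=\sum_{e\in U}\omega(0,e)\,e,\qquad
a(\omega):=\sum_{e\in U}\omega(0,e)\,e\otimes e .
\]
Thus $L_\omega$ is a discrete version of $\frac12\tr(aD^2u)+b\cdot Du$ with a
drift of order one.

The \emph{environment viewed from the particle} is the Markov chain
$\evp{t}:=\theta_{X_t}\omega$. Its transition operator and time averages are
\[
\Pi f(\omega):=\sum_{e\in U}\omega(0,e)f(\theta_e\omega),\qquad
A_nf:=\frac1n\sum_{t=0}^{n-1}\Pi^tf
=\frac1nE_\omega\sum_{t=0}^{n-1}f(\evp{t}).
\]
A measure on $\Omega$ is called \emph{invariant} if it is invariant for this
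chain.

\begin{definition}
Fix a unit vector $\ell\in\R^d$. The \emph{level} of $x\in\Z^d$ is $x\cdot\ell$,
and $Z_t:=X_t\cdot\ell$. For an interval $I\subset\R$, let $\F_I$ be the
$\sigma$-field generated by the $\omega(x,\cdot)$ with $x\cdot\ell\in I$. A
function or an event has \emph{width $r$} if it is $\F_{[-r,r]}$-measurable.
\end{definition}

A function of finite width may depend on infinitely many sites. If $f$ has
width $r$, then $\Pi^tf$ has width $r+Mt$.

\subsection{Main assumptions and some notations}

We work under the following assumptions, for some unit vector $\ell$ and some
$\kappa\in(0,1]$.
\begin{enumerate}[({A}1)]
\item $\PP$ is invariant under the shifts $\theta_x$, $x\in\Z^d$.
\item $b\cdot\ell=0$ and $\ell\cdot a\ell\ge\kappa$, $\PP$-almost surely.
\item One of the following holds.
\begin{enumerate}[(a)]
\item $\F_{(-\infty,s)}$ and $\F_{[s,\infty)}$ are independent for every
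$s\in\R$. In this case we put $m:=0$ and $e_*:=0$.
\item There are an integer $m\ge1$ and $e_*\in U$ with $e_*\cdot\ell>0$ such
that $\omega(0,e_*)\ge\kappa$ almost surely, and $\F_{(-\infty,s)}$ and
$\F_{[s+me_*\cdot\ell,\infty)}$ are independent for every $s\in\R$.
\end{enumerate}
\end{enumerate}
Every i.i.d.\ law satisfies (A1) and (A3)(a). Case (b) covers uniformly elliptic
nearest-neighbor environments with a finite range of dependence. The main
example is an i.i.d.\ nearest-neighbor environment with
\begin{equation}\label{eq:example}
\omega(x,e_1)=\omega(x,-e_1)\ge\kappa/2
\end{equation}
and no condition on the other transition probabilities.

The space of \emph{balanced directions} is
\[
V:=\{\xi\in\R^d:\ b\cdot\xi=0\ \ \PP\text{-a.s.}\}\ni\ell .
\]
Let $\pi$ be the orthogonal projection onto $V$, and $a_V:=\pi a\pi$. From now
on we restrict $\Omega$ to the environments in which $\pi b=0$ and the
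inequalities in (A2), (A3) hold at every site. Unless stated otherwise,
$c,C,\alpha$ are positive constants that depend only on $(d,M,\kappa,m)$. The
values of $c$ and $C$ may vary between occurrences.

\subsection{Earlier results in the literature}

The results recalled here concern nearest-neighbor walks. None of them is used
in our proofs. The first is due to Lawler \cite{L} under uniform ellipticity,
to Guo and Zeitouni \cite{GZ} under ellipticity, and to Berger and Deuschel
\cite{BD} in general.

\begin{thmx}\label{thm:A}
Let $\PP$ be i.i.d.\ with $\omega(0,e)=\omega(0,-e)$ almost surely and
$\E\,\omega(0,e)>0$ for all $e\in\{\pm e_1,\dots,\pm e_d\}$. Then the quenched
invariance principle holds, with a deterministic nondegenerate covariance.
\end{thmx}

In this fully balanced setting the theory is quantitative. Without ellipticity,
see \cite{BCDG}. Under uniform ellipticity and for $d\ge3$, Guo and Tran
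\cite{GT} obtained the rate $R^{-1}$ for the Dirichlet problem in a ball of
radius $R$. Guo, Sprekeler and Tran \cite{GST} improved it, for well-prepared
data, to $R^{-3/2}$ when $d=3$ and to $R^{-2}\log R$ when $d\ge4$.

The next two theorems allow a drift in some directions. They are due to
Bolthausen, Sznitman and Zeitouni \cite{BSZ} and to Baur \cite{Baur},
respectively.

\begin{thmx}\label{thm:B}
Let $\PP$ be i.i.d.\ and uniformly elliptic. Suppose that the probabilities of
the steps $\pm e_1,\dots,\pm e_{k}$ are deterministic and symmetric, where
$k\ge5$. Then $X_n/n$ converges almost surely to a deterministic limit.
\end{thmx}

Functional central limit theorems are proved in \cite{BSZ} for larger $k$.

\begin{thmx}\label{thm:C}
Let $d\ge3$. Let $\PP$ be i.i.d., balanced in the direction $e_1$, invariant
under the coordinate reflections, and a sufficiently small perturbation of the
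simple random walk. Then the quenched invariance principle holds.
\end{thmx}

Deuschel, Guo and Ram\'irez \cite{DGR} treat environments in which the
unbalanced coordinates are ballistic and evolve autonomously. For general
i.i.d.\ environments, a deterministic velocity has recently been obtained in the
two-valued case \cite{HS}, and follows in the elliptic case from the zero--one
law announced in \cite{OAI}. These two works are about the velocity, not about
averages of general functions of the environment.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}. There is a probability measure $\Q$ on $\Omega$ with the
following properties.
\begin{enumerate}[(i)]
\item For all $r,n\ge2$ and every $f$ of width $r$ with $|f|\le1$,
\begin{equation}\label{eq:main}
\PP\left(|A_nf-E_\Q f|>C\Big(\frac{\log r}{\log n}\Big)^{\alpha}\right)
\le \exp(-n^{1/8}).
\end{equation}
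\item $\Q$ is invariant and ergodic, and every event $E$ of width $r\ge2$
satisfies
\begin{equation}\label{eq:tempered}
\Q(E)\le Cr^2\,\PP(E)^{1/(20d)} .
\end{equation}
Conversely, let $Q$ be an invariant probability measure. If $Q\ll\PP$, or if for
some $K\ge1$ we have $Q(E)\le Kr^K\PP(E)^{1/K}$ for all such $r$ and $E$, then
$Q=\Q$.
\item The laws of $\omega(0,\cdot)$ under $\Q$ and under $\PP$ are equivalent.
\item The map $\PP\mapsto\Q$ is weakly continuous on the set of laws that
satisfy {\rm(A1)--(A3)} with the same $(U,\kappa,m)$.
\end{enumerate}
\end{theorem}

Define the velocity and the effective matrix by
\[
v:=E_\Q b,\qquad \bar a:=E_\Q a_V .
\]

\begin{theorem}\label{thm:clt}
Assume {\rm(A1)--(A3)}.
\begin{enumerate}[(i)]
\item For every bounded $f$ of finite width and $\PP$-a.e.\ $\omega$, we have
$P_\omega$-a.s.
\[
\frac1n\sum_{t=0}^{n-1}f(\evp{t})=E_\Q f+O\big((\log n)^{-\alpha}\big).
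\]
In particular, $X_n/n\to v$.
\item For $\PP$-a.e.\ $\omega$, the process $n^{-1/2}\pi X_{\lfloor nt\rfloor}$
converges weakly under $P_\omega$ to a Brownian motion in $V$ with covariance
$\bar a$. For $\xi\in V$, we have $\xi\cdot\bar a\xi>0$ if and only if
$\E[\xi\cdot a\xi]>0$.
\item If $\bar a$ has rank at least $3$, then $|\pi X_t|\to\infty$ almost
surely. In particular, the walk is transient.
\end{enumerate}
\end{theorem}

Let $D_R:=\{x\in\Z^d:|\pi x|<R\}$. This set is a ball if $V=\R^d$ and a cylinder
otherwise.

\begin{theorem}\label{thm:dir}
Assume {\rm(A1)--(A3)}. Let $\psi$ be a function of $\omega(0,\cdot)$ with
$|\psi|\le1$, and put $\bar\psi:=E_\Q\psi$. Let $\bar u\in C^3(V)$ and
$f\in C^1(V)$ be bounded together with their derivatives, and suppose that
$\frac12\tr(\bar aD^2\bar u)=\bar\psi f$ in the unit ball of $V$. For $R\ge2$,
let $u$ be the bounded solution of
\[
\begin{cases}
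L_\omega u(x)=R^{-2}f(\pi x/R)\,\psi(\theta_x\omega),&x\in D_R,\\
u(x)=\bar u(\pi x/R),&x\notin D_R .
\end{cases}
\]
Then, with probability at least $1-C\exp(-R^{1/20})$,
\[
\max_{x\in D_R,\ |x|\le R^3}|u(x)-\bar u(\pi x/R)|
\le C(\log R)^{-\alpha}\big(\|\bar u\|_{C^3}+\|f\|_{C^1}\big).
\]
\end{theorem}

To our knowledge, the ergodic theorem and the convergence of $X\cdot e_1$ to a
Brownian motion are new for the model \eqref{eq:example} in every dimension
$d\ge2$. Compared with Theorem~\ref{thm:B}, one coordinate replaces five, and
its jump rates may be random. Compared with Theorem~\ref{thm:C}, the smallness,
the symmetry and the restriction $d\ge3$ are removed, but the invariance
principle is obtained for the balanced coordinates only.

\begin{remark}
The theorems apply in the following situations.
\begin{itemize}
\item \emph{I.i.d., uniformly elliptic nearest-neighbor environments whose drift
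values do not span $\R^d$.} For example, if $b$ takes at most $d$ values, then
either we are in this case, or the values are linearly independent and the walk
is non-nestling.
\item \emph{The setting of Theorem~\ref{thm:A}.} Here (A2) holds with
$\ell=d^{-1/2}(1,\dots,1)$ and $\kappa=1/d$. We get a proof of
Theorem~\ref{thm:A} that uses neither the ABP principle nor percolation, and a
homogenization rate whose constants depend \emph{only on $d$}, however
degenerate the law is.
\item \emph{Independent layers.} The environments in the hyperplanes
$\{x\cdot e_1=k\}$ may be i.i.d.\ copies of any stationary field satisfying
\eqref{eq:example}. No mixing or ergodicity is needed within a layer.
\end{itemize}
\end{remark}

The proof of Theorem~\ref{thm:main} iterates a contraction estimate,
Proposition~\ref{prop:key}: averaging over a time $r^7$ removes a fixed fraction
of the range of any function of width $r$. To see why, let $0\le g\le1$ have
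width $r$. Suppose that in some environments the walk sees mostly $g\approx0$,
that in others it sees mostly $g\approx1$, and that neither scenario is very
rare. We play three facts against each other.

First, the environment viewed from the particle has relative entropy
$O(\log r)$, and there are about $\log r$ dyadic scales available. Hence, at many
scales, some slab ahead of the walker is almost independent of everything
behind that slab. Second, with probability of order $1/\log r$, the martingale
$Z$ has a point of increase in this slab: it sets a record and does not go back
below it for a long time. The walk then explores new territory only, so it
cannot tell the two scenarios apart. In at least one scenario, the running
average of $g$ must therefore jump. Summed over the scales, the two logarithms
cancel and the expected number of jumps is of order one. Third, a square
function estimate shows that this number is small in both scenarios.

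Several ingredients come from earlier work. Decoupling at record times is the
regeneration idea of Sznitman and Zerner \cite{SZ}, and its non-ballistic
counterpart is the cut point method of \cite{BSZ}. The order $1/\log n$ for the
probability of a point of increase of a symmetric random walk is due to Peres
\cite{Peres}. We prove the lower bound that we need by the usual second moment
method. Square functions for ergodic averages are classical \cite{JOR}, and
selecting a scale by pigeonholing entropy is familiar from \cite{Tao}. Forced
steps were used to handle dependence in \cite{CZ}, and invariant measures that
are absolutely continuous only on part of the lattice appear in \cite{RA}.
Zeitouni \cite[Challenging Problem 4]{Z} asked for a positive density of cut
points in non-ballistic models where no component of the walk is independent of
the environment. We do not construct these. The new point is that points of
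increase, although far rarer, suffice for the ergodic theorem.

\begin{remark}
We prove nothing about the fluctuations of the unbalanced coordinates. Under
(A1)--(A3) they need not be diffusive, as the Matheron--de Marsily model
\cite{MdM} shows. We do not claim that $\Q\ll\PP$ on the full $\sigma$-field,
and we do not know whether the logarithmic rate is optimal in this generality.
\end{remark}

\section{Preliminaries}

\subsection{The martingale coordinate}

By (A2), in every environment $Z$ is a martingale whose increments are bounded
by $M$ and have conditional variance at least $\kappa$. Let
\[
\tau_z:=\min\{t\ge0:Z_t\ge z\}.
\]
For $h>0$ and an integer $T\ge1$, write $\sigma:=\tau_{3h}$ and define the event
\begin{equation}\label{eq:G}
G:=\Big\{\sigma\le \tfrac T{16},\quad Z_t\ge0\text{ for }t\le\sigma,\quad
|Z_t-3h|<h\text{ for }\sigma\le t\le\sigma+T\Big\}.
\end{equation}

\begin{lemma}\label{lem:mart}
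There is an integer $K_1=K_1(M,\kappa)$ such that the following hold for every
$\omega\in\Omega$.
\begin{enumerate}[(i)]
\item For every interval $I$ of length $|I|\ge1$, we have
$\sum_{t<n}P_\omega(Z_t\in I)\le C|I|\sqrt n$.
\item Let $p\ge0$, $q>0$, and let $\tau$ be the exit time of $Z$ from $[-p,q)$.
Then $\kappa E_\omega\tau\le E_\omega Z_\tau^2\le(p+q+M)^2$ and
\[
\frac{p}{p+q+M}\le P_\omega(Z_\tau\ge q)\le\frac{p+M}{p+q+M}.
\]
\item If $z\ge M$ and $T\ge K_1z^2$, then $P_\omega(\tau_z\le T/16)\ge1/4$.
\item If $h\ge12M$ and $T\ge K_1h^2$, then
$P_\omega(G)\ge ch^{-1}\exp(-CT/h^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a convex $\phi$ such that $\phi''$ is the indicator of the
$M$-neighborhood of $I$ and $|\phi'|\le|I|+2M$. Then
\[
\frac\kappa2\sum_{t<n}P_\omega(Z_t\in I)\le E_\omega[\phi(Z_n)-\phi(0)]
\le(|I|+2M)M\sqrt n .
\]

(ii) Apply optional stopping to the submartingale $Z_t^2-\kappa t$ and to the
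martingale $Z_t$, and use that the overshoot is at most $M$.

(iii) By (ii), $Z$ leaves $[-z,z)$ at the top with probability at least $1/3$,
and the mean exit time is at most $9z^2/\kappa$. Markov's inequality gives the
claim when $K_1$ is large.

(iv) Let $\tau$ be the exit time from $[0,3h)$ and $c_1:=\kappa/(4M^2)$. Since
$E_\omega Z_1^+=\frac12E_\omega|Z_1|\ge\kappa/(2M)$, we have
$P_\omega(Z_1\ge c_1)\ge c_1$. Applying (ii) at time $1$ for the lower bound and
at time $0$ for the upper bound,
\[
\frac{c_1^2}{4h}\le P_\omega(Z_\tau\ge3h)\le\frac{M}{3h+M}.
\]
The upper bound yields
$\kappa E_\omega\tau\le E_\omega Z_\tau^2\le M(3h+M)+M^2\le5Mh$. Hence
$P_\omega(\tau>T/16)\le80M/(\kappa K_1h)\le c_1^2/(8h)$ when $K_1$ is large. So
the first two conditions in \eqref{eq:G} hold with probability at least
$c_1^2/(8h)$.

For the third condition, let $\phi(z):=(1-z^2/h^2)_+^2$, and let $\Delta$ be a
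centered random variable with $|\Delta|\le M$. If $|z|\ge2h/3$, then $\phi$ is
convex on $[z-M,z+M]$, so $E\phi(z+\Delta)\ge\phi(z)$. If $|z|<2h/3$, then
$\phi(z)\ge1/4$, and $\phi''\ge-4/h^2$ gives
$E\phi(z+\Delta)\ge\phi(z)-2M^2/h^2$. In both cases
\[
E\phi(z+\Delta)\ge(1-8M^2/h^2)\,\phi(z).
\]
Now $\phi\le1$, $\phi$ vanishes outside $(-h,h)$, and $\phi(Z_\sigma-3h)\ge1/2$.
By induction on $T$, the third condition has probability at least
$\frac12(1-8M^2/h^2)^T$ given the walk up to time $\sigma$.
\end{proof}

\subsection{Rare events along the walk}

The next lemma says that the walk spends little time in a rare configuration,
regardless of how it moves in the unbalanced directions.

\begin{lemma}\label{lem:sparse}
There is $C_1=C_1(M,\kappa,m)$ such that, for every event $E$ of width $r\ge1$
and all integers $n,k\ge1$,
\[
\PP\big(A_n\one_E>C_1kr/\sqrt n\,\big)\le\big((3Mn)^d\,\PP(E)\big)^k .
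\]
\end{lemma}

\begin{proof}
Call $x$ bad if $|x|\le Mn$ and $\theta_x\omega\in E$, and let $w:=2r+mM$. By
(A3), points whose levels differ pairwise by more than $w$ are bad
independently. So, outside an event of probability at most
$((3Mn)^d\PP(E))^k$, there are no $k$ bad points with this separation. By
considering a maximal separated family, we see that the levels of all bad points
are then covered by at most $k$ intervals of length $2w$. The conclusion follows
from Lemma~\ref{lem:mart}(i).
\end{proof}

\subsection{A square function estimate}

For $j\ge0$, let $T_j:=K_14^j$. For a sequence $(\xi_t)_{t\in\Z}$, define the
future and past averages
\[
\xi^+_j(s):=\frac1{T_j}\sum_{t=s}^{s+T_j-1}\xi_t,\qquad
\xi^-_j(s):=\frac1{T_j}\sum_{t=s-T_j}^{s-1}\xi_t .
\]

\begin{lemma}\label{lem:square}
For every finitely supported real sequence $\xi$,
\[
\sum_{j\ge0}\sum_{s\in\Z}\big(\xi_j^+(s)-\xi_j^-(s)\big)^2
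\le C\sum_{t\in\Z}\xi_t^2 .
\]
\end{lemma}

\begin{proof}
The map $\xi\mapsto\xi_j^+-\xi_j^-$ has Fourier multiplier
$(1-e^{-\mathrm{i}T_j\lambda})\,T_j^{-1}\sum_{t=0}^{T_j-1}e^{\mathrm{i}t\lambda}$.
On the fundamental period centered at $0$, its modulus is at most
$C\min\{T_j|\lambda|,(T_j|\lambda|)^{-1}\}$. The sum over $j$ of the squares of
these bounds is bounded uniformly in $\lambda$. Plancherel's identity finishes
the proof.
\end{proof}

\section{Contracting the range of $A_Ng$}

This section contains the main estimate.

\begin{proposition}\label{prop:key}
For every $B\ge1$ there are $\eps\in(0,\frac12]$ and $r_*<\infty$, depending
only on $(B,d,M,\kappa,m)$, such that the following holds. If $r\ge r_*$ is an
integer, $N=r^7$, and $g:\Omega\to[0,1]$ has width $r$, then
\[
\min\big\{\PP(A_Ng\le\eps),\ \PP(A_Ng\ge1-\eps)\big\}\le r^{-B}.
\]
\end{proposition}

\begin{proof}
We first fix
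\[
c_0:=\frac{\kappa^m}{16M},\qquad C_2:=2(B+8d),\qquad
\text{and an integer $K$ with }\ 2\sqrt{C_2/K}\le\frac{c_0}4 .
\]
We write $C_K$ for constants that may also depend on $K$, but not on $\eps$, $r$
or $g$. The number $\eps\le c_0/64$ is chosen in the last step, and $r$ is
assumed to be large in terms of $(K,d,M,\kappa,m)$.

Let $g_0:=g$, $g_1:=1-g$ and $E_i:=\{A_Ng_i\le\eps\}$. We assume that
$\PP(E_i)>r^{-B}$ for both $i=0$ and $i=1$, and derive a contradiction in six
steps.

\medskip
{\bf Step 1.} We bound the number of jumps of the running average from above.
Under the law $\mathbf P_i$, sample $\omega$ from $\PP(\cdot\,|E_i)$, run the
walk from $0$, and choose independently a uniform time $s\in\{0,\dots,N-1\}$.
Put $\xi_t:=g_i(\evp{t})$ for $0\le t<N$, and $\xi_t:=0$ otherwise. Then
$0\le\xi_t\le1$ and $\mathbf E_i\sum_t\xi_t\le\eps N$. Averaging over $s$ and
using Lemma~\ref{lem:square}, we get
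\begin{equation}\label{eq:upper}
\mathbf E_i\,\xi_j^-(s)\le\eps\quad\text{for all }j,\qquad\qquad
\sum_{j\ge0}\mathbf E_i\big(\xi_j^+(s)-\xi_j^-(s)\big)^2\le C\eps .
\end{equation}

\medskip
{\bf Step 2.} We find slabs that are almost independent of what lies behind
them. Let $Q_i$ be the law of $\evp{s}$ under $\mathbf P_i$. For measurable
$F\ge0$, (A1) gives
\[
E_{Q_i}F\le r^B\sum_{|x|\le MN}\E[F(\theta_x\omega)]\le r^{B+8d}\,\E F .
\]
Thus $Q_i$ has a density $D^i\le r^{B+8d}$ with respect to $\PP$. For $y\in\R$,
define
\[
D^i_y:=\E\big[D^i\,\big|\,\F_{(-\infty,y)}\big],\qquad
H(y):=\sum_{i=0,1}\E\big[D^i_y\log D^i_y\big].
\]
Then $0\le H\le C_2\log r$. For $y<y'$, the increment
$\E[D^i_{y'}\log D^i_{y'}]-\E[D^i_y\log D^i_y]$ is the relative entropy of
$D^i_{y'}\PP$ with respect to $D^i_y\PP$. Therefore $H$ is nondecreasing, and
Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
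\E|D^i_{y'}-D^i_y|\le\sqrt{2(H(y')-H(y))}\qquad\text{for }i=0,1 .
\end{equation}

For large $r$, there are at least $\log_2r-1\ge\log r$ integers $j$ with
$r^2\le2^j\le r^3$. Call such a $j$ \emph{good} if $H(2^j)-H(2^{j-1})\le2C_2$.
Since $H$ increases by at most $C_2\log r$ in total, at least $\frac12\log r$ of
them are good.

In Steps 3--5 we fix a good $j$ and write
\[
T:=T_j,\qquad h:=\frac{2^j}{16K}.
\]
Then $T/h^2=256K_1K^2$. Since $r$ is large, we also have
\begin{equation}\label{eq:sizes}
h\ge\max\{r,12M,mM\},\qquad m\le T/8,\qquad T\le K_1r^6\le c_0N/8 .
\end{equation}
Divide $[2^{j-1},2^j)$ into $K$ intervals of length $8h$. On one of them, say
$[y,y+8h)$, the function $H$ increases by at most $2C_2/K$. By
\eqref{eq:pinsker} and the choice of $K$,
\begin{equation}\label{eq:fresh}
\E|D^i_{y+8h}-D^i_y|\le c_0/4\qquad\text{for }i=0,1 .
\end{equation}

\medskip
{\bf Step 3.} We define a weighted count of the points of increase in this slab.
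Let $G$ and $\sigma$ be as in \eqref{eq:G}. For a walk started at $0$ in the
environment $\omega$, and for $i=0,1$, put
\[
W^i(\omega,X):=\frac{\one_G}{h\,P_\omega(G)}\,
\one\Big\{\frac1T\sum_{t=\sigma}^{\sigma+T-1}g_i(\evp{t})\ge\frac12\Big\},
\qquad q^i(\omega):=E_\omega W^i .
\]
By Lemma~\ref{lem:mart}(iv), $W^i\le C_K$. Dividing by $P_\omega(G)$ makes the
bounds on $q^i$ independent of $K$: we have $q^i\le1/h$, and $q^0+q^1\ge1/h$
because $g_0+g_1=1$.

On $G$, the level of the walk stays in $[0,4h]$ up to time $\sigma+T$, and in
$[2h,4h]$ from time $\sigma$ to time $\sigma+T$. Since $g$ has width $r\le h$,
the function $q^i$ is $\F_{[0,5h]}$-measurable. Choose $i=i(j)\in\{0,1\}$ with
$\E q^i\ge1/(2h)$, and write $W,q,D_y$ for $W^i,q^i,D^i_y$.

Consider the set of levels
\[
S:=\{y+kM:\ k=0,\dots,\lfloor h/M\rfloor-1\},\qquad \frac h{2M}\le\#S\le h .
\]
For $z\in S$ we have $z\le Z_{\tau_z}<z+M\le y+h$. Define $W_z:=0$ if
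$\tau_z>T/16$, and otherwise
\[
W_z:=\left(\prod_{t=\tau_z}^{\tau_z+m-1}
\frac{\kappa\,\one\{X_{t+1}-X_t=e_*\}}{\omega(X_t,e_*)}\right)
W\big(\evp{\tau_z+m},\,X_{\tau_z+m+\cdot}-X_{\tau_z+m}\big).
\]
The product is at most $1$, and it is empty when $m=0$. So $W_z\le C_K$. By the
strong Markov property,
\begin{equation}\label{eq:cond}
E_\omega[W_z\,|\,X_0,\dots,X_{\tau_z}]
=\kappa^m\,\one\{\tau_z\le T/16\}\,q(\theta_{X_{\tau_z}+me_*}\omega)\le\frac1h .
\end{equation}
Set
\[
\cN:=\sum_{z\in S}W_z,\qquad \Phi(\omega):=E_\omega\cN\in[0,1].
\]
If $\cN>0$, then there is a time $t_0\le T/16+m+T/16\le T/4$ such that the
average of $g_i(\evp{t})$ over $t_0\le t<t_0+T$ is at least $1/2$. Hence
\begin{equation}\label{eq:jump}
\cN>0\quad\Longrightarrow\quad\frac1T\sum_{t=0}^{T-1}g_i(\evp{t})\ge\frac14 .
\end{equation}

\medskip
{\bf Step 4.} We claim that
\begin{equation}\label{eq:first}
E_{Q_i}\Phi\ge\tfrac34c_0 .
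\end{equation}
By \eqref{eq:cond},
\[
\Phi(\omega)=\kappa^m\sum_{z\in S}\ \sum_{x:\ z\le x\cdot\ell<z+M}
P_\omega\big(\tau_z\le T/16,\ X_{\tau_z}=x\big)\;q(\theta_{x+me_*}\omega).
\]
In each summand, the probability is $\F_{(-\infty,z)}$-measurable, and so is
$D_y$. By \eqref{eq:sizes}, the last factor is
$\F_{[z+me_*\cdot\ell,\,y+8h)}$-measurable. By (A3) it is independent of
$\F_{(-\infty,z)}$, and by (A1) its mean is $\E q$. Since $M\le z\le2^j$,
Lemma~\ref{lem:mart}(iii) applies. Together with $\E D_y=1$, it gives
\[
\E[D_y\Phi]=\kappa^m\,\E q\sum_{z\in S}\E\big[D_yP_\omega(\tau_z\le T/16)\big]
\ge\kappa^m\cdot\frac1{2h}\cdot\frac h{2M}\cdot\frac14=c_0 .
\]
The same formula shows that $\Phi$ is $\F_{(-\infty,y+8h)}$-measurable, so
$E_{Q_i}\Phi=\E[D_{y+8h}\Phi]$. As $0\le\Phi\le1$, claim \eqref{eq:first} follows
from \eqref{eq:fresh}.

\medskip
{\bf Step 5.} We claim that, for every $\omega$,
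\begin{equation}\label{eq:second}
E_\omega\cN^2\le C_K\log r .
\end{equation}
By \eqref{eq:cond}, $E_\omega W_z^2\le C_K/h$. Next, let $z<z'$ be in $S$, and
note that $z'<z+h$. If $W_z>0$, then after time $\tau_z$ the level reaches $z'$
before it drops below $z$. This last event is determined by the walk up to time
$\tau_{z'}$, and by Lemma~\ref{lem:mart}(ii) its probability is at most
$2M/(z'-z)$. Using $W_z\le C_K$ and then \eqref{eq:cond} at the level $z'$, we
obtain
\[
E_\omega[W_zW_{z'}]\le C_K\,\frac{2M}{z'-z}\cdot\frac1h .
\]
Summation over $z,z'\in S$ gives $E_\omega\cN^2\le C_K(1+\log h)$. Since
$h\le r^3$, this proves \eqref{eq:second}.

\medskip
{\bf Step 6.} We return to the law $\mathbf P_i$, where $i=i(j)$. Let $\cN_s$ be
the count $\cN$ for the walk $X_{s+\cdot}-X_s$ in the environment $\evp{s}$.
Given $(\omega,s,X_0,\dots,X_s)$, its mean is $\Phi(\evp{s})\le1$. The event
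\[
\mathcal G:=\{\xi_j^-(s)\le1/8,\ \ s\le N-T\}
\]
is determined by $(\omega,s,X_0,\dots,X_s)$. By \eqref{eq:upper} and
\eqref{eq:sizes}, its complement has probability at most $8\eps+T/N\le c_0/4$.
Therefore, by \eqref{eq:first},
\[
\mathbf E_i[\cN_s\one_{\mathcal G}]\ge E_{Q_i}\Phi-c_0/4\ge c_0/2 .
\]
On $\mathcal G\cap\{\cN_s>0\}$, implication \eqref{eq:jump} gives
$\xi_j^+(s)\ge1/4$, and so $\xi_j^+(s)-\xi_j^-(s)\ge1/8$. By the
Cauchy--Schwarz inequality and \eqref{eq:second},
\[
\mathbf E_i\big(\xi_j^+(s)-\xi_j^-(s)\big)^2
\ge\frac1{64}\,\frac{\mathbf E_i[\cN_s\one_{\mathcal G}]^2}{\mathbf E_i[\cN_s^2]}
\ge\frac{c_0^2}{C_K\log r}.
\]
We sum this over the good $j$, of which there are at least $\frac12\log r$.
Comparing with \eqref{eq:upper} for both values of $i$, we find
$2C\eps\ge c_0^2/(2C_K)$. This is a contradiction if $\eps$ is small enough in
terms of $(B,d,M,\kappa,m)$.
\end{proof}

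\section{Bounding $A_nf-E_\Q f$}

In this section we iterate Proposition~\ref{prop:key}. Let $\eps$ and $r_*$ be
the constants that it provides for $B=321d$. We enlarge $r_*$ so that it is an
integer with $r_*\ge3M$ and $\sqrt{r_*}\ge22C_1$, and we set
\[
\alpha:=\log_8\frac1{1-\eps}.
\]

\begin{proposition}\label{prop:iter}
Let $r_0\ge r_*$ be an integer, and let $f$ have width $r_0$ and satisfy
$|f|\le1$. Then $\bar f:=\lim_{n\to\infty}\E A_nf$ exists, and for all $n\ge2$,
\begin{equation}\label{eq:iter}
\PP\left(|A_nf-\bar f|>C\Big(\frac{\log r_0}{\log n}\Big)^\alpha\right)
\le\exp(-n^{1/8}).
\end{equation}
If in addition $\PP(f\ne0)\le r_0^{-40d}$, then $|\bar f|\le2r_0^{-2}$.
\end{proposition}

\begin{proof}
Define
\[
r_{k+1}:=r_k^8,\qquad N_k:=r_k^7,\qquad f_0:=f,\qquad f_{k+1}:=A_{N_k}f_k .
\]
Since $r_k+MN_k\le r_{k+1}$, the function $f_k$ has width $r_k$. It is a convex
combination of the $\Pi^tf$ with $t\le r_k$.

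\medskip
{\bf Step 1.} We construct closed intervals $I_k\subset[-1,1]$ such that the
events $E_k:=\{f_k\notin I_k\}$ satisfy
\begin{equation}\label{eq:Ek}
\PP(E_k)\le r_k^{-40d}
\end{equation}
and
\begin{equation}\label{eq:Ik}
|I_{k+1}|\le(1-\eps)|I_k|+2r_k^{-2},\qquad
I_{k+1}\subset I_k+[-r_k^{-2},r_k^{-2}].
\end{equation}
We start with $I_0:=\{0\}$ if $\PP(f\neq0)\le r_0^{-40d}$, and with
$I_0:=[-1,1]$ otherwise.

Given $I_k$, let $\tilde f_k(\omega)$ be the point of $I_k$ nearest to
$f_k(\omega)$. Then $|f_k-\tilde f_k|\le2\cdot\one_{E_k}$. We apply
Lemma~\ref{lem:sparse} with $n=N_k$ and exponent $11$. Outside an event of
probability at most $(r_k^{8d}r_k^{-40d})^{11}=r_k^{-352d}$, it gives
\[
|f_{k+1}-A_{N_k}\tilde f_k|\le22C_1r_k^{-5/2}\le r_k^{-2}.
\]
Next, we apply Proposition~\ref{prop:key} to $\tilde f_k$, rescaled affinely so
that $I_k$ becomes $[0,1]$. It yields a closed interval $I'\subset I_k$ of length
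$(1-\eps)|I_k|$ that contains $A_{N_k}\tilde f_k$ outside an event of probability
at most $r_k^{-321d}$. If $I_k$ is a point, we simply take $I'=I_k$.

Let $I_{k+1}$ be the closed $r_k^{-2}$-neighborhood of $I'$ in $[-1,1]$. Then
\eqref{eq:Ik} holds, and
$\PP(E_{k+1})\le2r_k^{-321d}\le r_{k+1}^{-40d}$.

\medskip
{\bf Step 2.} Let $J_k:=I_k+[-2r_k^{-2},2r_k^{-2}]$. By \eqref{eq:Ik}, these
intervals are nested. Since $r_k^{-2}\le4^{-k}$ and $\eps\le1/2$, we also have
$|J_k|\le C(1-\eps)^k$. Let $\bar f$ be their common point. If $I_0=\{0\}$, then
$|\bar f|\le2r_0^{-2}$.

\medskip
{\bf Step 3.} If $n<r_0^4$, the event in \eqref{eq:iter} is empty for large $C$.
Otherwise, choose $k$ with $r_k^4\le n<r_{k+1}^4=r_k^{32}$. By \eqref{eq:Ek},
\[
(3Mn)^d\,\PP(E_k)\le r_k^{-7d}\le e^{-1}.
\]
Lemma~\ref{lem:sparse} with exponent $\lceil n^{1/8}\rceil$ shows that, outside
an event of probability at most $\exp(-n^{1/8})$,
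\[
A_n\one_{E_k}\le2C_1n^{1/8}r_k/\sqrt n\le2C_1n^{-1/8}.
\]
We have $|A_n\Pi^tf-A_nf|\le2t/n$, and therefore $|A_nf_k-A_nf|\le2r_k/n$. Also,
$A_n\tilde f_k$ takes values in $I_k$. Outside the same event, it follows that
\[
|A_nf-\bar f|\le\frac{2r_k}n+2A_n\one_{E_k}+|J_k|\le Cn^{-1/8}+C\,8^{-\alpha k}.
\]
Finally, $8^{k+1}>\log n/(4\log r_0)$. This proves \eqref{eq:iter}, which in turn
implies $\E A_nf\to\bar f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $\PP_n$ be the probability measure defined by $E_{\PP_n}f=\E A_nf$. Given
$r\ge2$, apply Proposition~\ref{prop:iter} with $r_0=\max\{\lceil r\rceil,r_*\}$,
and note that $\log r_0\le C\log r$. The estimate is uniform over all $f$ of
width $r$ with $|f|\le1$. Hence the restrictions of $\PP_n$ to $\F_{[-r,r]}$
converge in total variation. The limits are consistent as $r$ varies. By
Kolmogorov's extension theorem, there is a probability measure $\Q$ with
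$E_\Q f=\bar f$ for all bounded $f$ of finite width. Now \eqref{eq:main} follows
from \eqref{eq:iter}.

(ii) Since $|A_n\Pi f-A_nf|\le2\|f\|_\infty/n$, we have $E_\Q\Pi f=E_\Q f$ for
bounded $f$ of finite width. So $\Q$ is invariant.

Let $E$ have width $r\ge2$. If $\PP(E)=0$, the last assertion of
Proposition~\ref{prop:iter} applies to $\one_E$ for all large $r_0$, and
$\Q(E)=0$. Otherwise, put $r_0:=\lfloor\PP(E)^{-1/(40d)}\rfloor$. If
$r_0\ge\max\{r,r_*\}$, the same assertion gives
$\Q(E)\le2r_0^{-2}\le8\PP(E)^{1/(20d)}$. If not, then
$\PP(E)^{-1/(40d)}\le Cr$, and the right side of \eqref{eq:tempered} is at least
$1$ for a suitable constant. This proves \eqref{eq:tempered}.

Now let $Q$ be invariant and satisfy one of the two conditions in (ii). The event
in \eqref{eq:main} has width $r+Mn$, so under either condition its
$Q$-probability tends to $0$ as $n\to\infty$. Thus $A_nf\to E_\Q f$ in $L^1(Q)$
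for all bounded $f$ of finite width. As $E_QA_nf=E_Qf$, we get $Q=\Q$.

In particular, this convergence holds in $L^1(\Q)$. The $A_n$ are contractions
of $L^1(\Q)$, so by density it extends to all $f\in L^1(\Q)$. Every
$\Pi$-invariant function is therefore constant, that is, $\Q$ is ergodic.

(iii) In view of \eqref{eq:tempered}, it remains to show that if
$E\in\sigma(\omega(0,\cdot))$ and $\Q(E)=0$, then $\PP(E)=0$. We define sites
$x_0=0,x_1,x_2,\dots$ as follows. In case (A3)(a), let $x_{i+1}:=x_i+e$, where
$e$ is the first element of $U$, in a fixed order, with $e\cdot\ell>0$ and
$\omega(x_i,e)>0$. Such an $e$ exists by (A2). In case (A3)(b), let
$x_i:=i(m+1)e_*$.

In both cases the walk visits each $x_i$ with positive probability. Moreover, the
vectors $\omega(x_i,\cdot)$ are i.i.d.\ under $\PP$, because the levels of the
$x_i$ increase strictly, by more than $me_*\cdot\ell$ at each step, and $x_i$ is
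determined by the earlier vectors. Consider the event
\[
F_k:=\{\theta_{x_i}\omega\notin E\text{ for all }i<k\},
\]
which has width $(m+1)Mk$. By invariance, $\Pi^t\one_E=0$ $\Q$-a.s.\ for every
$t$, and so $\Q(F_k)=1$. Then \eqref{eq:tempered} gives
$1\le Ck^2(1-\PP(E))^{k/(20d)}$ for all $k\ge2$. This forces $\PP(E)=0$.

(iv) Let $f$ be continuous and depend on finitely many sites. Then $A_nf$ is
continuous, so $\E A_nf$ depends continuously on $\PP$. By \eqref{eq:main},
$\E A_nf\to E_\Q f$ uniformly over the laws under consideration. Hence $E_\Q f$
depends continuously on $\PP$.
\end{proof}

\section{The invariance principle and the Dirichlet problem}

By \eqref{eq:main}, (A1) and a union bound, every $f$ of width $r\ge2$ with
$|f|\le1$ satisfies
\begin{equation}\label{eq:unif}
\PP\left(\max_{|x|\le n^{20}}|A_nf(\theta_x\omega)-E_\Q f|
>C\Big(\frac{\log r}{\log n}\Big)^\alpha\right)\le(3n^{20})^d\exp(-n^{1/8}).
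\end{equation}
By the Borel--Cantelli lemma, for $\PP$-a.e.\ $\omega$ the event in
\eqref{eq:unif} occurs for finitely many $n$ only.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
(i) Assume $|f|\le1$, and let $k:=\lceil n^{1/4}\rceil$. Split $\{0,\dots,n-1\}$
into $\lfloor n/k\rfloor$ blocks of length $k$ and a remainder of length less
than $k$. Given the walk up to time $ik$, the sum of $f(\evp{t})$ over the block
starting at $ik$ has mean $kA_kf(\evp{ik})$. Since $|X_{ik}|\le Mn\le k^{20}$ for
large $n$, \eqref{eq:unif} shows that this mean is
$k\big(E_\Q f+O((\log n)^{-\alpha})\big)$, uniformly in $i$.

The block sums minus their conditional means are martingale differences bounded
by $2k$. By Azuma's inequality, their total exceeds $n^{3/4}$ in absolute value
with $P_\omega$-probability at most $2\exp(-cn^{1/4})$. The Borel--Cantelli lemma
gives the first claim. The second follows because
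$X_n-\sum_{t<n}b(\evp{t})$ is a martingale with bounded increments.

(ii) Under $P_\omega$, the process $\pi X$ is a martingale with bounded
increments. Its predictable covariation at time $n$ is $\sum_{t<n}a_V(\evp{t})$,
which is $n\bar a+o(n)$ almost surely by (i). The martingale functional central
limit theorem \cite[Chapter 7, Theorem 1.4]{EK} gives the convergence. The
criterion for $\xi\cdot\bar a\xi>0$ follows from Theorem~\ref{thm:main}(iii),
applied to the event $\{\xi\cdot a\xi>0\}$.

(iii) In this part, constants may depend on $\bar a$. Since
$\ell\cdot\bar a\ell\ge\kappa$, we can choose $\xi_1,\xi_2,\xi_3\in V$ such that
$\xi_1$ is parallel to $\ell$ and $\xi_i\cdot\bar a\xi_j=\delta_{ij}$. Let
$Y(x):=(x\cdot\xi_i)_{i\le3}\in\R^3$ and $Y_t:=Y(X_t)$. The function
$\phi(y):=|y|^{-1/2}$ satisfies $\Delta\phi=-\frac14|y|^{-5/2}$ on
$\R^3\setminus\{0\}$.

Let $R=2^j$ and $n:=\lceil R^{1/4}\rceil$. Suppose that $|x|\le MR^3$ and that
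$y:=Y(x)$ satisfies $|y|\ge\sqrt R$. We expand $\phi$ to second order at each
step, replace $D^2\phi(Y_t)$ by $D^2\phi(y)$, and apply \eqref{eq:unif} to the
entries of $a_V$. For $\PP$-a.e.\ $\omega$, this gives
\[
E^x_\omega\phi(Y_n)-\phi(y)
=n|y|^{-5/2}\Big(-\frac18+O\big((\log n)^{-\alpha}\big)+O\big(n/|y|\big)\Big),
\]
which is negative for all large $j$.

Let $\sigma_R:=\min\{t:|Y_t|\ge R\}$. For large $j$, the sequence
$\phi(Y_{\sigma_R+kn})$, $k\ge0$, is therefore a supermartingale if we stop it
once $|Y_{\sigma_R+kn}|<\sqrt R$ or $\sigma_R+kn>R^3$. Its initial value is at
most $R^{-1/2}$. Hence
\[
P_\omega\big(|Y_{\sigma_R+kn}|<\sqrt R\text{ for some $k$ with }
\sigma_R+kn\le R^3\big)\le R^{-1/4}.
\]
By Lemma~\ref{lem:mart}(ii), $P_\omega(\sigma_{2R}>R^3)\le C/R$. Both bounds are
summable in $j$. So, almost surely for all large $j$, we have
$|Y_t|\ge\sqrt R-Cn$ for all $t\in[\sigma_R,\sigma_{2R}]$. Thus
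$|Y_t|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
We may assume that $\|\bar u\|_{C^3}+\|f\|_{C^1}\le1$ and that $R$ is large. Let
$\tau$ be the exit time from $D_R$. Since $|Z_t|<R$ for $t<\tau$,
Lemma~\ref{lem:mart}(ii) gives $E^x_\omega\tau\le CR^2$ for every $x$. By optional
stopping, the bounded solution $u$ exists and is unique. Define
\[
\Xi(y,\omega):=\tfrac12\tr\big((a_V(\omega)-\bar a)D^2\bar u(y)\big)
-f(y)\big(\psi(\omega)-\bar\psi\big).
\]
This function is bounded, and Lipschitz in $y$. Taylor's formula, the identity
$\pi b=0$ and the equation for $\bar u$ show that, for $x\in D_R$,
\[
L_\omega\big[\bar u(\pi\cdot/R)-u\big](x)
=R^{-2}\,\Xi(\pi x/R,\theta_x\omega)+O(R^{-3}).
\]
Consequently,
\begin{equation}\label{eq:rep}
u(x)-\bar u(\pi x/R)
=R^{-2}E^x_\omega\sum_{t<\tau}\Xi(\pi X_t/R,\evp{t})+O(R^{-1}).
\end{equation}

Let $n:=\lceil\sqrt R\rceil$, and apply \eqref{eq:unif} to $\psi$ and to the
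entries of $a_V$. The exceptional event has probability at most
$C\exp(-R^{1/20})$. Fix $\omega$ outside it, and let $|x|\le R^3$. At a cost of
$O(n)$, we replace the sum in \eqref{eq:rep} by the sum over all full blocks
$[kn,(k+1)n)$ with $kn<\tau$.

Consider a block with $kn<R^3$, so that $|X_{kn}|\le(M+1)R^3\le n^{20}$. Freezing
the first argument of $\Xi$ at $\pi X_{kn}/R$ changes each term by $O(n/R)$. By
\eqref{eq:unif}, the conditional mean of the block sum, given the walk up to time
$kn$, is then at most $Cn\big((\log R)^{-\alpha}+n/R\big)$ in absolute value.
Since
\[
n\sum_{k\ge0}P^x_\omega(kn<\tau)\le E^x_\omega\tau+n\le CR^2,
\]
these blocks contribute at most $CR^2(\log R)^{-\alpha}$ in total.

The blocks with $kn\ge R^3$ contribute at most
$C\big(E^x_\omega(\tau-R^3)_++n\big)$. This is at most $CR$, by the Markov
property and the bound $P^x_\omega(\tau>R^3)\le C/R$. Inserting these estimates
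into \eqref{eq:rep} proves the theorem.
\end{proof}

\end{document}
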